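\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label={(\roman*)}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cir}{circ}
\DeclareMathOperator{\tw}{tw}

\title{Nearly Longest Cycles in Planar Graphs:\\ The Thinning Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subgraph $G'$ of a graph $G$ is \emph{faithful} to a vertex set $S$ if vertices of $S$ that lie on a common cycle of $G$ also lie on a common cycle of $G'$, and likewise for paths with prescribed ends in $S$. We show that planar graphs can be thinned out to faithful subgraphs of logarithmic treewidth: for every planar graph on $n$ vertices and every $k \geq 2$, one can compute $k$ subgraphs of treewidth at most $3k+O(\log n)$ that are faithful to sets $S_1,\dots,S_k$, such that every vertex is missing from only $O(\log n)$ of these sets. The logarithmic terms cannot both be lowered to $o(\log n/\log\log n)$.

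As the main application, we obtain a polynomial-time approximation scheme for longest cycles and longest paths in planar graphs. For every $\eps>0$, a cycle whose length is at least $1-\eps$ times the circumference can be computed deterministically in time $n^{O(1/\eps)}$, and the same holds for paths and for arbitrary non-negative weights. To our knowledge, not even a constant-factor approximation was known for Hamiltonian polyhedral graphs. In general graphs, no constant factor is achievable unless $\mathrm{P}=\mathrm{NP}$.
\end{abstract}

\section{Introduction}
Tutte's theorem~\cite{Tutte} determines the circumference of every 4-connected planar graph: it is the number $n$ of vertices. One step lower in connectivity, this precise knowledge is lost. The circumference $\cir(G)$ of a 3-connected planar (i.e.\ \emph{polyhedral}) graph $G$ can be as large as $n$ and as small as $\Theta(n^{\log_3 2})$~\cite{ChenYu,MoonMoser}, and it is NP-hard to compute even if $G$ is cubic~\cite{GJT}.

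The traditional response is to search for subclasses in which long cycles are guaranteed. For essentially 4-connected planar graphs, a line of work that began with Jackson and Wormald~\cite{JW} led to the tight lower bound $\min\{\lfloor\frac23(n+4)\rfloor,n\}$, which is due to Kessler and Schmidt~\cite{KS} and to Wigal and Yu~\cite{WY}. Kessler and Schmidt derive it from their Isolation Lemma, which also finds such a cycle in quadratic time, and they present this lemma as a first step towards one universal mechanism for the longest cycles of polyhedral classes. A bound in terms of $n$, however, describes only the worst members of a class. We ask for an efficient method that applies to \emph{every} planar graph and comes close to the circumference of \emph{that particular} graph.

Without planarity, there is no such method unless $\mathrm{P}=\mathrm{NP}$. Karger, Motwani and Ramkumar~\cite{KMR} ruled out every constant approximation factor for longest paths, and Bazgan, Santha and Tuza~\cite{BST} did so for longest paths and cycles in cubic Hamiltonian graphs; see~\cite{BH,Gabow} for algorithms with weaker guarantees. Constant factors are known for special planar classes, such as the essentially 4-connected planar graphs (where~\cite{KS} gives the factor $\frac23$) and the solid grid graphs~\cite{SB}. We are not aware of any earlier constant-factor approximation for planar graphs, even under the promise that the input is polyhedral and Hamiltonian.

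Here, we achieve the factor $1-\eps$ for all planar graphs and every $\eps>0$. This will follow from a structural statement that does not mention lengths at all. Let a subgraph $G'$ of $G$ be \emph{faithful} to a set $S \subseteq V(G')$ if
\begin{itemize}
\item for every cycle $C$ of $G$ that meets $S$, some cycle of $G'$ contains $V(C)\cap S$, and
\item for every path $P$ of $G$ with both end vertices in $S$, some path of $G'$ with the same end vertices contains $V(P)\cap S$.
\end{itemize}
The vertices of $S$ may be visited in a different order. We write $\tw$ for treewidth and take logarithms to base two. Our main result reads as follows.

\begin{lemma}[Thinning Lemma]\label{lem:main}
There is a constant $c$ such that, for every planar graph $G$ on $n\geq4$ vertices and every integer $k\geq2$, there are vertex sets $S_1,\dots,S_k$ and subgraphs $G_1,\dots,G_k$ of $G$ such that
\begin{enumerate}
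\item every $G_r$ is faithful to $S_r$,
\item every $G_r$ satisfies $\tw(G_r)\leq 3k+c\log n$, and
\item every vertex of $G$ is missing from at most $c\log n$ of the sets $S_1,\dots,S_k$.
\end{enumerate}
These sets and subgraphs can be computed in time polynomial in $n$ and $k$.
\end{lemma}

The term $c\log n$ cannot be replaced with $o(\log n/\log\log n)$, as we show in Section~\ref{sec:tight}. We make no attempt to optimize $c$.

The outer frame of the proof is Baker's shifting technique~\cite{Baker}. On its own, this technique fails for longest cycles, because deleting a single layer of the graph may cut a long cycle into many short pieces. We therefore give up only the obligation to visit certain layers, and prove that the cycle can then be rerouted to pass through them at most twice. The rerouting belongs to the irrelevant vertex method of Robertson and Seymour~\cite{RS}. The closest earlier result is due to Gahlawat, Rathod and Zehavi~\cite{GRZ}: a cycle through $t$ prescribed vertices of a plane graph can avoid the center of any $O(\log t)$ concentric cycles that enclose none of these vertices. As in their work and in~\cite{Adler}, we consider a solution with the fewest edges outside a given family of cycles. A related local rerouting lemma that does not need planarity was given by Bentert, Cavallaro and Wiederrecht~\cite{BCW}.

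In our setting, prescribed vertices lie on both sides of the layers, and the layers branch like a tree instead of being concentric. Insisting on logarithmically many concentric cycles would cost a second logarithmic factor, and with it the polynomial running time. We contribute a linear bound on how often a minimal solution switches between the members of an arbitrary family of disjoint cycles (Lemma~\ref{lem:switch}). This bound tolerates slow exponential branching, and a covering argument shows that the branching is slow at all but $O(\log n)$ depths on the way to any vertex.

The subgraphs of the Thinning Lemma serve all weight functions at once.

\begin{corollary}\label{cor:weights}
Let $0<\eps<1$ and $k\geq(2+1/\eps)\,c\log n$ in Lemma~\ref{lem:main}. Let $\omega$ assign non-negative weights to the vertices of $G$, and let $C$ be a cycle or path of $G$ of total weight $\omega(C)>0$. Then some $G_r$ contains a cycle, or a path with the same end vertices, respectively, of weight at least $(1-\eps)\,\omega(C)$.
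\end{corollary}
\begin{proof}
Let $b:=c\log n$. For at least $k-2b\geq b/\eps$ indices $r$, the set $S_r$ contains the end vertices of $C$, if there are any. The sum of $\omega(V(C)-S_r)$ over these indices is at most $b\,\omega(C)$, so that one of them satisfies $\omega(V(C)-S_r)\leq\eps\,\omega(C)$. Then $C$ meets $S_r$, and the claim follows from the faithfulness of $G_r$.
\end{proof}

Thus, $O(\frac1\eps\log n)$ explicit subgraphs of treewidth $O(\frac1\eps\log n)$ capture the longest cycles of a planar graph up to the factor $1-\eps$. In Section~\ref{sec:algorithms}, we deduce the following theorem along with its weighted version.

\begin{theorem}\label{thm:ptas}
Given $0<\eps<1$ and a planar graph $G$ on $n$ vertices that is not a forest, a cycle of length at least $(1-\eps)\cir(G)$ can be computed deterministically in time $n^{O(1/\eps)}$. The analogous statements hold for longest paths and for longest paths between two given vertices.
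\end{theorem}

In particular, a cycle of length at least $(1-\eps)n$ can be found in every Hamiltonian planar graph in polynomial time, for every fixed $\eps$. By~\cite{GJT}, the running time cannot be made polynomial in both $n$ and $1/\eps$ unless $\mathrm{P}=\mathrm{NP}$.

\section{Preliminaries}
Graphs are finite, simple and undirected. Auxiliary \emph{multigraphs} may have loops and parallel edges, and hence cycles of length one and two. For disjoint subgraphs $Y$ and $Z$, a \emph{$Y$--$Z$ path} joins $Y$ to $Z$ and has no inner vertex in $Y\cup Z$. Subgraphs of a plane graph inherit its embedding.

The \emph{interior} of a cycle $Z$ of a plane graph is the bounded region of $\mathbb{R}^2-Z$, and the \emph{disc} $D(Z)$ is the union of $Z$ and its interior. We say that $Z$ \emph{encloses} everything that is contained in its interior. Two disjoint cycles have disjoint discs unless one encloses the other. If $Y$ encloses $Z$, the \emph{annulus} between $Y$ and $Z$ is $D(Y)$ minus the interior of $Z$; it contains both cycles.

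For a plane graph $G$, let $G^1:=G$, and obtain $G^{\ell+1}$ from $G^\ell$ by deleting the vertices on the outer face of $G^\ell$. These deleted vertices have \emph{level} $\ell$. A \emph{rim} of level $\ell$ is a cycle in the boundary of the outer face of $G^\ell$. We use the following standard facts. The first holds because the bounded faces of this boundary graph are precisely the interiors of its cycles.
\begin{enumerate}
\item[L1:] The interiors of the rims of level $\ell$ are pairwise disjoint and contain exactly the vertices of level greater than $\ell$.
\item[L2:] The levels of two vertices on a common face differ by at most one, and every vertex of level $\ell\geq2$ shares a face with a vertex of level $\ell-1$. Passing to a subgraph does not increase any level.
\item[L3:] If all levels are at most $p$, then $\tw(G)\leq3p-1$ (see~\cite{Bodlaender}).
\end{enumerate}

Faithfulness to a fixed set $S$ is transitive: a faithful subgraph of a faithful subgraph of $G$ is a faithful subgraph of $G$. We may therefore thin out a graph one place at a time.

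\section{Proof of the Thinning Lemma}
Fix a plane graph $G$ on $n\geq4$ vertices and an integer $k\geq2$, and let
\[
K:=10^4 \qquad\text{and}\qquad R:=K\lceil\log n\rceil\geq2K.
\]
Section~\ref{sec:arcs} proves the linear bound on switches. Section~\ref{sec:collars} turns this bound into a local deletion that preserves faithfulness. Section~\ref{sec:rule} selects the sets $S_r$ and the places at which we delete, and Section~\ref{sec:proof} bounds the treewidth of what remains.

\subsection{Arcs and Chords}\label{sec:arcs}
The following lemma does not refer to $G$. It will be applied to the union of a cycle with a family of disjoint cycles, after their common subpaths have been contracted. The exchanges behind its Claims~2 and~3 are the 2-opt and double-bridge moves of local search for the traveling salesman problem (cf.~\cite{LK}).

\begin{lemma}\label{lem:switch}
Let a multigraph $U$ be the edge-disjoint union of a Hamiltonian cycle $C$ and a 2-factor $F$. Let $M\subseteq E(C)$ be non-empty such that
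\begin{enumerate}
\item $U-M$ is planar,
\item $C$ is the only cycle of $U$ that contains $M$, and
\item $M$ contains every edge of $C$ that has an end on a cycle of $F$ of length at most two.
\end{enumerate}
Then at most $102|M|$ edges of $C-M$ join two different cycles of $F$.
\end{lemma}
\begin{proof}
Let $t:=|M|$. Orient $C$, and write $aCb$ for its directed subpath from $a$ to $b$. The $t$ components of $C-M$ are paths, which we call \emph{arcs}. The orientation gives a linear order $<$ on the vertices of each arc. A \emph{chord} is an edge of $F$ that is not a loop.

\medskip\noindent
\emph{Claim 1. Every chord joins two different arcs.}

Otherwise, the chord can replace the subpath of the arc between its ends, contrary to~(ii).

\medskip\noindent
\emph{Claim 2. If $uu'$ and $vv'$ are chords such that $u<v$ on one arc and $u'$ and $v'$ lie on a common arc, then $v'\leq u'$.}

Otherwise, $u,v,u',v'$ are distinct and appear in this order on $C$. Then the two chords and the paths $vCu'$ and $v'Cu$ form a cycle that contains $M$, contrary to~(ii).

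\medskip
Let $\Gamma$ be the graph whose vertices are the arcs, in which two arcs are adjacent if a chord joins them. As a minor of $U-M$, it is planar, so it has at most $3t$ edges. Let $P$ and $P'$ be adjacent in $\Gamma$. By Claim~2, the chords between them can be listed as $e_1,\dots,e_m$ such that their ends increase weakly on $P$ and decrease weakly on $P'$. Fix one such list for every edge of $\Gamma$. Call $e_i$ \emph{inner} if $3\leq i\leq m-2$, and \emph{outer} otherwise. There are at most $12t$ outer chords in total.

No vertex is incident to three chords, so $e_i$ and $e_{i+2}$ have no common end. Hence, for every inner chord $yy'$ with $y\in P$ and $y'\in P'$, there are chords $xx'$ and $zz'$ with
\begin{equation}\label{eq:inner}
x<y<z \text{ on } P \qquad\text{and}\qquad z'<y'<x' \text{ on } P'.
\end{equation}
This property is symmetric in $P$ and $P'$.

\medskip\noindent
\emph{Claim 3. Let $P,P',P''$ be distinct arcs in this cyclic order on $C$. If $yy'$ and $uu''$ are inner chords with $y,u\in P$, $y'\in P'$ and $u''\in P''$, then $u<y$.}

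Suppose that $y\leq u$. By~\eqref{eq:inner}, there are a chord $xx'$ with $x<y$ and $y'<x'$, and a chord $vv''$ with $u<v$ and $v''<u''$. The vertices $x,y,u,v,y',x',v'',u''$ appear in this order on $C$ and are distinct, except that possibly $y=u$. The four disjoint paths
\[
x'Cv'',\qquad vCy',\qquad yCu,\qquad u''Cx
\]
are joined to one cycle by the chords $v''v$, $y'y$, $uu''$ and $xx'$. This cycle omits from $C$ only the edges of $xCy$, $uCv$, $y'Cx'$ and $v''Cu''$, each of which lies in an arc. Thus, it contains $M$, contrary to~(ii). This proves Claim~3.

\medskip
By Claim~3, if a vertex is incident to two inner chords, both lead to the same arc, which we call the \emph{partner} of the vertex. Claim~3 also shows that, along an arc $P$, a partner never returns once it has been followed by a different one. Hence, at most $\deg_\Gamma(P)$ edges of $P$ join two vertices that have different partners. Over all arcs, these are at most $6t$ edges.

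Call a vertex \emph{special} if it is an end of an outer chord or is joined by a chord to such an end. Every outer chord accounts for at most four special vertices, so at most $96t$ edges of $C$ have a special end.

Let $uv$ be an edge of an arc $P$, with $u<v$, that has no special end and joins different cycles of $F$. By~(iii), both cycles have length at least three. Thus, $u$ and $v$ are each incident to two chords, and these are inner. It remains to show that $u$ and $v$ have different partners, as then there are at most $96t+6t$ edges to be counted.

Suppose that both have the partner $P'$. Let $w<w'$ be the two neighbors of $u$ in $F$, which lie on $P'$, and let $p\neq u$ be the other neighbor of $w$ in $F$. As $u$ is not special, $wp$ is inner, so $p\in P$. If $p<u$, Claim~2 for $pw$ and $uw'$ gives $w'\leq w$, which is false. Moreover, $p\neq v$, since $p$ lies on the same cycle of $F$ as $u$. Hence, $u<v<p$. Let $vv'$ be a chord. Claim~2 for $uw$ and $vv'$ gives $v'\leq w$, and Claim~2 for $vv'$ and $pw$ gives $w\leq v'$. So $v'=w$, and $u$ and $v$ lie on the same cycle of $F$, a contradiction.
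\end{proof}

\subsection{Collars and Necks}\label{sec:collars}
In this subsection, let $H$ be a subgraph of $G$ and let $S\subseteq V(H)$. We describe a place in $H$ that is shielded from $S$ by many layers of cycles, which may branch slowly.

\begin{definition}
A \emph{collar} of $H$ (with respect to $S$) is a sequence $\X_K\subseteq\X_{K+1}\subseteq\dots\subseteq\X_R$ of sets of cycles of $H-S$ such that the cycles of $\X_R$ are pairwise disjoint and the following conditions hold.
\begin{enumerate}
\item[C1:] $\X_K=\{Y_{-K},\dots,Y_K\}$, where $Y_i$ encloses $Y_{i+1}$ for every $i<K$, and the annulus between $Y_{-K}$ and $Y_K$ contains neither a vertex of $S$ nor a further cycle of $\X_R$.
\item[C2:] For every $j<R$, every path of $H$ from a cycle of $\X_j$ to $S$ or to a cycle of $\X_R-\X_j$ meets a cycle of $\X_{j+1}-\X_j$.
\item[C3:] $|\X_j|\leq(2j+1)\,2^{j/K}$ for every $j$.
\end{enumerate}
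The \emph{neck} of the collar is the annulus between its \emph{outer cycle} $Y_0$ and its \emph{inner cycle} $Y_1$.
\end{definition}

Fix a collar. We treat cycles and paths simultaneously as follows. Given a cycle of $H$ that meets $S$, let $T$ be the set of its vertices in $S$, and let a \emph{tour} be a cycle of $H$ that contains $T$. Given a path of $H$ with distinct ends $x,y\in S$, let $T$ again be the set of its vertices in $S$, add a new edge $e^*=xy$ that is not part of the embedding, and let a \emph{tour} be a cycle of the multigraph $H+e^*$ that contains $T$ and $e^*$. In both cases, $T\neq\emptyset$ and a tour exists. To prove that a subgraph containing $S$ is faithful, it suffices to find in each case a tour that lies in this subgraph, apart from $e^*$.

Let $C$ be a tour with the fewest edges that do not belong to a cycle of $\X_R$. Call $Z\in\X_R$ \emph{loose} if the graph $C\cap Z$ has at most two components; this includes the case that $C$ misses $Z$.

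\begin{lemma}\label{lem:loose}
There are loose cycles $Y_a$ and $Y_b$ with $a\leq-2$ and $b\geq2$.
\end{lemma}
\begin{proof}
Let $h\in\{-K/2,K/2\}$. We extend the collar to the indices $K/2\leq j<K$ by setting
\[
\X_j:=\{Y_i : |i-h|\leq j-K/2\}.
\]
The sets are still nested and satisfy~C3. They also satisfy~C2: by~C1 and the Jordan curve theorem, every path in question meets one of the two cycles $Y_i$ with $|i-h|=j-K/2+1$. It suffices to show that $\X_{K-2}$ contains a loose cycle. Suppose that it does not. In particular, $C\cap Y_h$ has at least three components.

A \emph{step} is a subpath of $C$ that joins two different cycles of $\X_R$, has no inner vertex on a cycle of $\X_R$, and contains no vertex of $T$. Let $q_j$ be the number of steps with both ends on cycles of $\X_j$, and let $z_j$ be the number of loose cycles in $\X_j$. We claim that
\begin{equation}\label{eq:growth}
q_j\leq\tfrac{102}{103}\,q_{j+1}+4z_j \qquad\text{for every } K/2\leq j<R.
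\end{equation}

Fix $j$, and let $X$ be the union of those cycles of $\X_j$ that meet $C$. As $T$ avoids $X$, the components of $C\cap X$ are paths. Call the subpaths of $C$ between consecutive components \emph{ears}. Obtain a multigraph $U$ from $C\cup X$ by contracting every component of $C\cap X$ and suppressing all vertices of degree two. Then $C$ becomes a Hamiltonian cycle $\bar C$ of $U$ whose edges correspond to the ears, and $X$ becomes the complementary 2-factor $F$. The cycles of $F$ of length at most two come from loose cycles.

Say that an ear \emph{escapes} if it contains a vertex of $T$ or of a cycle of $\X_R-\X_j$. Follow an escaping ear from one of its ends up to the first such vertex. The resulting path does not contain $e^*$. By~C2, it meets a cycle of $\X_{j+1}-\X_j$, necessarily in its last vertex. It is therefore a step that is counted by $q_{j+1}$ but not by $q_j$. Hence, at most $q_{j+1}-q_j$ ears escape, and at least one does because $T\neq\emptyset$.

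Let $M\subseteq E(\bar C)$ correspond to the ears that escape or have an end on a loose cycle. At most $4z_j$ ears are of the latter kind, so
\[
1\leq|M|\leq q_{j+1}-q_j+4z_j.
\]
We check the assumptions of Lemma~\ref{lem:switch}. If $e^*$ exists, it lies in an escaping ear. Thus, $U-M$ is a minor of $H$, which gives~(i). The choice of $M$ gives~(iii). For~(ii), suppose that a cycle of $U$ other than $\bar C$ contains $M$. By inserting a subpath of the contracted path at each of its vertices, we lift it to a cycle $C'$ of $C\cup X$. This cycle contains all escaping ears and is therefore a tour. It omits all edges of some ear that does not escape, and these edges belong to no cycle of $\X_R$. All edges of $C'$ outside $C$ belong to $X$, so $C'$ contradicts the choice of $C$.

Every step counted by $q_j$ is an ear that does not escape. Hence, it has an end on a loose cycle or corresponds to an edge of $\bar C-M$ that joins different cycles of $F$. Lemma~\ref{lem:switch} gives
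\[
q_j\leq 4z_j+102\,(q_{j+1}-q_j+4z_j),
\]
which is~\eqref{eq:growth}.

Let $j_0:=K/2+1$. An escaping ear for $j=K/2$ shows that $q_{j_0}\geq1$. We have $q_R\leq n$, $z_j=0$ for $j\leq K-2$, and $\frac{102}{103}\leq2^{-1/100}$. Iterating~\eqref{eq:growth} and applying~C3 yields
\[
1\leq q_{j_0}\leq 2^{-(R-j_0)/100}\,n+\sum_{j=K-1}^{R-1}(8j+4)\,2^{j/K-(j-j_0)/100}.
\]
As $R-j_0\geq R/2\geq5000\log n$, the first term is at most $n^{-49}$. Every $j\geq K-1=9999$ satisfies $j-j_0\geq0.49j$ and $8j+4\leq2^{j/500}$, so its summand is at most $2^{-j/500}$. The sum is thus less than $1000\cdot2^{-19}$. The right-hand side is less than one, a contradiction.
\end{proof}

To \emph{thin} the neck, choose two disjoint $Y_0$--$Y_1$ paths of $H$, or as many as exist if there are no two. Call them the \emph{links} of the neck. Then delete all vertices and edges in the neck that belong neither to $Y_0\cup Y_1$ nor to a link.

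\begin{lemma}\label{lem:neck}
Thinning the neck of a collar gives a subgraph of $H$ that is faithful to $S$. If $Y_0$ encloses no vertex of $S$, so does deleting all vertices and edges in the interior of $Y_0$.
\end{lemma}
\begin{proof}
Neither operation deletes a vertex of $S$. Let $N$ be the neck, let $T$ and $C$ be as above, and let $Y_a$ and $Y_b$ be as in Lemma~\ref{lem:loose}. The vertices of $T$ cut $C$ into $|T|$ \emph{sections}, where the only section is closed if $|T|=1$. The edge $e^*$ forms a section by itself. Every other section that meets $N$ is divided by its first and last vertex in $N$ into two \emph{legs} and a \emph{core} between them; the core may be a single vertex. A leg is \emph{inner} if $Y_1$ encloses its end in $T$, and \emph{outer} otherwise. The other end of an inner leg lies on $Y_1$, and that of an outer leg lies on $Y_0$.

By~C1, every outer leg meets $Y_a$. As $Y_a$ avoids both $T$ and $N$, every component of $C\cap Y_a$ meets at most one leg. Hence, there are at most two outer legs. Using $Y_b$, we see that there are at most two inner legs as well. After removing the edges and inner vertices of the cores, the rest of $C$ meets $N$ only in the ends of the cores. Let $N'$ be the union of $Y_0$, $Y_1$ and the links. We replace the cores with paths of $N'$. Call a core \emph{crossing} if it has an inner and an outer leg.

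\begin{description}
\item[No core is crossing:] At most one core has two outer legs, and at most one has two inner legs. Replace the former with a subpath of $Y_0$ and the latter with a subpath of $Y_1$, keeping their ends.
\item[Exactly one core is crossing:] There are not enough legs for another core. The core contains a $Y_0$--$Y_1$ path, so a link exists and $N'$ is connected. Replace the core with a path of $N'$ that has the same ends.
\item[Two cores are crossing:] Again, there is no other core. Let $x_1,x_2\in Y_0$ and $y_1,y_2\in Y_1$ be the ends of the cores. The cores contain two disjoint $Y_0$--$Y_1$ paths, so there are two links and $N'$ is 2-connected. By Menger's theorem, $N'$ contains two disjoint paths from $\{x_1,x_2\}$ to $\{y_1,y_2\}$. The rest of $C$ consists of two paths. One of them avoids $e^*$ and thus stays on one side of $N$. Hence, one of these paths joins $x_1$ to $x_2$, and the other joins $y_1$ to $y_2$. Together with the two paths of $N'$, they form a single cycle.
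\end{description}
In every case, we obtain a tour that survives the thinning. If $Y_0$ encloses no vertex of $S$, there is no inner leg. Then the first case applies, and the new tour avoids the interior of $Y_0$.
\end{proof}

We will use the second statement of Lemma~\ref{lem:neck} only for concentric cycles. In that case, it is essentially the irrelevant vertex lemma of~\cite{GRZ}.

\subsection{Thinning Rule}\label{sec:rule}
We will build collars from rims. As rims of the same level may share a vertex, we first select a disjoint subfamily, in the manner of the heavy edges of Sleator and Tarjan~\cite{ST}.

The \emph{size} $s(Z)$ of a cycle $Z$ is the number of faces of $G$ that it encloses, so $1\leq s(Z)\leq2n$. By~L1, every rim of level $\ell+1\geq2$ is enclosed by a unique rim of level $\ell$, of which it is called a \emph{child}. For every rim that has children, declare one child of largest size to be \emph{heavy}. By~L1, the heavy rims are pairwise disjoint. A child that is not heavy has at most half the size of its parent. Including the rim of level one, we conclude that
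\begin{equation}\label{eq:light}
\text{every vertex is enclosed by at most $2+\log n$ rims that are not heavy.}
\end{equation}

The \emph{depth} $d(v)$ of a vertex $v$ is the number of heavy rims that enclose it. All vertices of a heavy rim have the same depth, which we call the depth of this rim. For $0\leq i<d(v)$, let $Z_i(v)$ be the unique heavy rim of depth $i$ that encloses $v$. Let an integer $i\geq R$ be \emph{calm} for $v$ if either $d(v)<i-R$, or $d(v)>i+R$ and
\begin{equation}\label{eq:calm}
s(Z_{i-j}(v))<2^{j/K}\,s(Z_{i+j}(v))\qquad\text{for every } K\leq j\leq R.
\end{equation}
The next lemma uses the covering argument that underlies the one-dimensional Hardy--Littlewood maximal inequality.

\begin{lemma}\label{lem:calm}
For every vertex $v$, all but at most $12R$ integers $i\geq R$ are calm for $v$.
\end{lemma}
\begin{proof}
At most $2R+1$ integers $i$ satisfy $|d(v)-i|\leq R$. The function $\varphi(i):=\log s(Z_i(v))$ is non-increasing and drops by at most $\log(2n)$ in total. Every further integer $i$ that is not calm is the center of a real interval $[i-j,i+j]$ with $\varphi(i-j)-\varphi(i+j)\geq j/K$. This interval contains $2j+1\leq3j$ integers, which is at most $3K$ times the drop of $\varphi$ on it.

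Choose a minimal subfamily of these intervals that has the same union. No point lies in three of its members, because one of any three intervals with a common point is covered by the other two. Hence, the drops on the chosen intervals sum to at most $2\log(2n)$, and their union contains at most $6K\log(2n)\leq9R$ integers. The total is at most $11R+1\leq12R$.
\end{proof}

For $1\leq r\leq k$, let
\[
I_r:=\{i\geq R : i\equiv r \pmod k\}
\]
and let $S_r$ be the set of vertices for which every $i\in I_r$ is calm. We now fix $r$ and consider collars with respect to $S:=S_r$. A heavy rim is \emph{live} if its disc contains a vertex of $S$, and \emph{dead} otherwise. Every heavy rim that encloses a live rim is live.

\begin{lemma}\label{lem:collar}
Every live rim $Z$ of depth $i\in I_r$ encloses exactly one live rim $Z^+$ of depth $i+1$. The annulus $N(Z)$ between $Z$ and $Z^+$ contains no further live rim. It is the neck of a collar in every subgraph of $G$ that contains $S$ and all live rims.
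\end{lemma}
\begin{proof}
For $K\leq j\leq R$, let $A_j$ be the heavy rim of depth $i-j$ that encloses $Z$, and let $\X_j$ be the set of live rims in $D(A_j)$ of depth at most $i+j$. These sets are nested.

Let $v\in S\cap D(A_j)$. Then $d(v)\geq i-R$. As $i$ is calm for $v$, we have $d(v)>i+R$; in particular, no cycle of $\X_R$ meets $S$. Moreover, $Z_{i-j}(v)=A_j$, so~\eqref{eq:calm} gives $s(Z_{i+j}(v))>2^{-j/K}s(A_j)$. Heavy rims of equal depth have disjoint discs. Hence, $\X_j$ contains fewer than $2^{j/K}$ rims of depth $i+j$, and every vertex of $S\cap D(A_j)$ is enclosed by one of them. Every rim of $\X_j$ therefore equals or encloses one of them, which proves~C3.

For $j=K$, there is exactly one such rim, since $Z$ is live. Thus, $\X_K$ is a chain $Y_{-K},\dots,Y_K$ with $Y_0=Z$, and $Y_K$ encloses all vertices of $S$ and all further live rims in $D(Y_{-K})$. This proves~C1 and the claims about $Z^+:=Y_1$.

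For~C2, let $K\leq j<R$. Let $\Omega$ be the interior of $A_{j+1}$ minus the discs of the rims of depth $i+j+1$ in $\X_{j+1}$. The open set $\Omega$ contains all rims of $\X_j$ and is bounded by rims of $\X_{j+1}-\X_j$. It contains no vertex of $S$, and every live rim that meets it belongs to $\X_{j+1}$. So a path as in~C2 either meets the boundary of $\Omega$ or ends on a rim of $\X_{j+1}-\X_j$.
\end{proof}

From now on, \emph{necks} are the annuli $N(Z)$ of Lemma~\ref{lem:collar}. As $k\geq2$, no two of them share a boundary cycle. Since no neck contains a further live rim, the necks are pairwise disjoint. The disc of a dead rim meets no live rim, so it is either contained in a neck or disjoint from all necks.

\begin{definition}[Thinning Rule]
Obtain $G_r$ from $G$ by the following operations, in which rims, depths and necks refer to $G$.
\begin{enumerate}
\item[T1:] Thin every neck.
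\item[T2:] Delete all vertices and edges in the interior of every dead rim $Z$ that lies in no neck, is enclosed by exactly $R$ dead rims, and encloses a heavy rim whose depth exceeds that of $Z$ by $R$.
\end{enumerate}
\end{definition}

\subsection{The Proof}\label{sec:proof}
We show that the graph $G_r$ has the two required properties.

\begin{lemma}\label{lem:faithful}
$G_r$ is faithful to $S_r$.
\end{lemma}
\begin{proof}
Perform the operations one at a time, starting with~T1. Thinning a neck preserves $S$ and all live rims. By Lemmas~\ref{lem:collar} and~\ref{lem:neck}, each operation of~T1 therefore gives a faithful subgraph of the current graph.

A rim $Z$ as in~T2 is the middle member $Y_0$ of a chain $Y_{-R},\dots,Y_R$ of dead rims, each of which encloses the next. This chain avoids all necks and so survives~T1. It also survives the other operations of~T2, because the rims to which~T2 applies have pairwise disjoint discs. As $D(Y_{-R})$ contains no vertex of $S$, the sets $\X_j:=\{Y_{-j},\dots,Y_j\}$ form a collar of the current graph. The second statement of Lemma~\ref{lem:neck} applies, and the claim follows by transitivity.
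\end{proof}

\begin{lemma}\label{lem:width}
$\tw(G_r)\leq3k+12R+1$.
\end{lemma}
\begin{proof}
Remove all necks from the plane, but keep their boundary cycles. We call the components of the remaining point set \emph{zones}. One zone is unbounded, and every other zone is bounded from the outside by the inner cycle of a neck, its \emph{top}. The \emph{holes} of a zone are the interiors of those outer cycles of necks that lie in the zone. The zones form the vertices of a tree whose edges are the necks.

Fix a zone. For every hole whose neck has two links, draw a new edge in the hole between the two ends of the links on its boundary, unless an edge in the zone joins them already. Let $J$ consist of these new edges and the part of $G$ in the zone. Let $W\subseteq J$ consist of the new edges and the part of $G_r$ in the zone. Let $\ell(v)$ denote the level of $v$ in $G$. Let $\ell_0$ be the level of the top, where $\ell_0:=1$ for the unbounded zone.

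We show by induction on $\ell(v)$ that every vertex $v$ of $J$ has level at most $\ell(v)-\ell_0+1$ in $J$. If $\ell(v)=\ell_0$, then $v$ lies on the top or on the outer face of $G$, and hence on the outer face of $J$. Otherwise, by~L2, $v$ shares a face $f$ of $G$ with a vertex $u$ of level $\ell(v)-1$. The top, if it exists, encloses $v$ and thus $f$. If $f$ were contained in a hole, $v$ would lie on the rim that bounds this hole, and~L1 would give $\ell(u)\geq\ell(v)$. Hence, $f$ lies in the zone and is a face of $J$. Applying~L2 to $J$ completes the induction.

Now let $v$ be a vertex of $W$. By~L1, $\ell(v)-\ell_0$ is the number of rims of level at least $\ell_0$ that enclose $v$. We count them in three groups.
\begin{itemize}
\item At most $2+\log n\leq R$ of them are not heavy, by~\eqref{eq:light}.
\item The live ones have consecutive depths. None of these depths is in $I_r$, as otherwise $v$ would lie in a hole. Hence, there are at most $R+k-1$ live ones.
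\item At most $2R$ of them are dead. Otherwise, consider the $(R+1)$st dead rim that encloses $v$, counted from the outside. It lies in no neck, since $v$ lies in a zone. So~T2 applies to it and deletes $v$.
\end{itemize}
Thus, all levels in $W$ are at most $k+4R$. By~L3, $W$ has a tree decomposition of width at most $3k+12R-1$. For every hole, the ends of the links on its boundary form a clique of $W$ and so lie in a common bag. Add the at most two ends of links on the top to all bags.

The links of a neck have a path decomposition of width at most two whose first bag contains their ends on the outer cycle and whose last bag contains their ends on the inner cycle. Attach these two bags to bags of the two adjacent zones that contain the respective ends. As the zones and necks form a tree, this gives a tree decomposition of $G_r$ of the claimed width.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
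Let $c:=20K$, so that $12R+1\leq c\log n$. Lemmas~\ref{lem:faithful} and~\ref{lem:width} give~(i) and~(ii). Since the sets $I_1,\dots,I_k$ are disjoint, Lemma~\ref{lem:calm} gives~(iii). An embedding, the rims, their sizes and depths, and the sets $S_r$ can be computed in polynomial time; raising~\eqref{eq:calm} to the power $K$ makes it a comparison of integers. The links of each neck are found by a flow computation.
\end{proof}

\subsection{Tightness}\label{sec:tight}
In Baker's decomposition, every vertex is lost only a constant number of times. For faithful subgraphs, a nearly logarithmic loss is unavoidable.

\begin{proposition}\label{prop:tight}
For every $w\geq2$, there are a planar graph $G$ on at most $2^{O(w\log w)}$ vertices and a non-empty set $X\subseteq V(G)$ such that $|S\cap X|<|X|/2$ whenever a subgraph of $G$ of treewidth at most $w$ is faithful to $S$.
\end{proposition}
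\begin{proof}
Let $m:=2w+2$. Let $B_0$ be a path of length two, whose ends are its \emph{poles}. Obtain $B_{i+1}$ from the $m\times m$ grid by replacing each of the $2m(m-1)$ edges with a copy of $B_i$, attached at its poles, and let two corners of the grid be the poles of $B_{i+1}$. The graph $G:=B_{4m}$ is planar and 2-connected and has the claimed order. Let $X$ be the set of middle vertices of all copies of $B_0$.

Let $G'$ be faithful to $S$ with $\tw(G')\leq w$. Call a copy \emph{occupied} if it contains a vertex of $S\cap X$. We claim that, in every copy of $B_{i+1}$, at least $m/2$ copies of $B_i$ are not occupied. Suppose otherwise. Then at least two are occupied. Any two vertices of $S\cap X$ lie on a common cycle of $G$, and hence of $G'$. Therefore, every occupied copy of $B_i$ contains a path of $G'$ between its poles. More than $m/2$ rows and more than $m/2$ columns of the grid consist of occupied copies only. So $G'$ has the $(w+1)\times(w+1)$ grid as a minor, which has treewidth $w+1$, a contradiction.

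At each of the $4m$ stages, at most a $1-\frac1{4m}$ fraction of the copies in any occupied copy is thus occupied. Hence, $|S\cap X|\leq(1-\frac1{4m})^{4m}|X|<|X|/2$.
\end{proof}

Suppose that Lemma~\ref{lem:main} holds for this graph with a positive integer $b$ in place of $c\log n$. For $k=3b$, some $S_r$ contains at least two thirds of $X$, while $\tw(G_r)\leq10b$. Proposition~\ref{prop:tight} then gives $10b>w=\Omega(\log n/\log\log n)$.

\section{Algorithms}\label{sec:algorithms}
It remains to solve the thinned instances exactly. Algorithms for longest cycles that are single-exponential in the width are well known (see e.g.~\cite{DPBF}). As we need weights and prescribed end vertices, we derive our version from the following theorem of Bodlaender, Cygan, Kratsch and Nederlof~\cite{BCKN}: given an edge-weighted graph on $n$ vertices and a tree decomposition of width $w$, a Hamiltonian cycle of minimum weight, if there is one, can be computed deterministically in time $2^{O(w)}n^{O(1)}$. For graphs of treewidth at most $w$, a decomposition of width $O(w)$ can be found within the same time bound~\cite{RS}. In this section, weights are non-negative integers, and running times omit a polynomial factor in their encoding length.

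\begin{lemma}\label{lem:exact}
In a vertex-weighted graph $H$ on $n$ vertices with $\tw(H)\leq w$, a cycle of maximum weight and a path of maximum weight between two given vertices $x\neq y$ can be computed in time $2^{O(w)}n^{O(1)}$, if they exist.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_m$ be the vertices other than $x$ and $y$. Add a path
\[
y\,c_0\,a_1b_1c_1\,a_2b_2c_2\dots a_mb_mc_m\,x
\]
with new inner vertices, and add the edges $a_iv_i$ and $b_iv_i$ for every $i$. Give $a_iv_i$ the weight of $v_i$, and give all other edges weight zero. A Hamiltonian cycle contains both edges at every $c_i$, and hence either $a_ib_i$ or $a_iv_ib_i$ for every $i$. Its remaining edges form an $x$--$y$ path of $H$, and its weight is the total weight of the vertices that this path misses. Every $x$--$y$ path of $H$ arises in this way.

It remains to choose the numbering such that the width grows only by a constant. Take a tree decomposition of $H$ of width $O(w)$. By duplicating bags, we may assume that its tree has maximum degree at most three and that every $v_i$ is assigned to its own node $t_i$ whose bag contains it. Number the vertices such that $t_1,\dots,t_m$ are in depth-first order. Add $x,y,c_0,c_m$ to all bags, $a_i$ and $b_i$ to the bag of $t_i$, and, for $1\leq i<m$, $c_i$ to all bags on the path from $t_i$ to $t_{i+1}$. Every tree edge lies on at most two of these paths, so every bag grows by a constant.

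This settles paths. For cycles, compute an $x$--$y$ path of maximum weight in $H-xy$ for every edge $xy$.
\end{proof}

The following theorem contains Theorem~\ref{thm:ptas} as the case in which edges have weight one and vertices have weight zero.

\begin{theorem}\label{thm:weighted}
Let $0<\eps<1$, and let $G$ be a planar graph on $n$ vertices with weights on its vertices and edges. If $G$ has a cycle, one whose weight is at least $1-\eps$ times the maximum can be computed deterministically in time $n^{O(1/\eps)}$. The same holds for paths and for paths between two given vertices.
\end{theorem}
\begin{proof}
By trying all pairs of end vertices, it suffices to consider cycles and paths with given distinct ends. Subdivide every edge once and move its weight to the new vertex. The resulting planar graph has $O(n)$ vertices, so we may assume that only vertices have weights. We may also assume that $n\geq4$.

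Apply the Thinning Lemma with $k:=\lceil(2+1/\eps)\,c\log n\rceil$. Solve the problem exactly by Lemma~\ref{lem:exact} in every $G_r$ in which it has a solution. Return the best of these solutions and one arbitrary solution in $G$; the latter covers the case that the optimum is zero. By Corollary~\ref{cor:weights}, the result has the required weight. As $\tw(G_r)=O(\frac1\eps\log n)$, the running time is $k^{O(1)}\cdot2^{O(\log n/\eps)}\cdot n^{O(1)}=n^{O(1/\eps)}$.
\end{proof}

We do not know whether a running time of the form $f(\eps)\,n^{O(1)}$ is possible. Lemma~\ref{lem:switch} uses planarity only through the sparsity of a minor, which suggests asking whether Theorem~\ref{thm:weighted} extends to every proper minor-closed class.

\end{document}
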